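\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\M{\mathcal{M}}
\def\bS{\mathbf{S}}
\def\bT{\mathbf{T}}
\def\bone{\mathbf{1}}
\def\ii{\mathrm{i}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{Support convergence beyond the single ring theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Keywords} Non-normal random matrices, Brown measure, strong convergence, subordination.

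\noindent{\bf Mathematics Subject Classification:} 46L54 (60B20, 47A10)

\begin{abstract}
Let $X$ be any $*$-polynomial, with matrix coefficients, in free self-adjoint or unitary variables. We prove that the support of the Brown measure of $X$ is the whole spectrum of $X$, provided the law $\mu$ of each variable satisfies $\int|t-x|^{-2}\mu(dt)=\infty$ at every $x$ in its support. The single ring model shows that no other law can be allowed. Consequently, strongly convergent random matrix models of $X$ have no eigenvalues away from the support of the Brown measure. For polynomials in independent Haar unitary matrices, the set of eigenvalues converges almost surely to this support, which is connected if the coefficients are scalar, and the spectral radius converges.
\end{abstract}

\section{The problem}

Guionnet and Zeitouni \cite{GZ} showed that the matrices $U_nT_nV_n$ of the single ring theorem \cite{GKZ} have no outliers: under assumptions on $T_n$, all their eigenvalues approach the annulus that carries the limiting eigenvalue distribution. This is the simplest instance of a general question. For any polynomial in asymptotically free matrices, free probability predicts a limiting eigenvalue distribution, the Brown measure. Do \emph{all} the eigenvalues approach its support?

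Let $a_1,\dots,a_d$ be $*$-free elements, each self-adjoint or unitary, that generate a von Neumann algebra $\M$ with a faithful normal tracial state $\tau$. Let $\mu_i$ be the law of $a_i$ and $K_i$ its support. Fix a noncommutative $*$-polynomial $P$ with coefficients in $M_k(\C)$, and put
$$X=P(a_1,\dots,a_d)\in M_k(\M).$$
On matrices over $\M$ we use the unnormalized trace $\Tr=\tr\otimes\tau$ and the Fuglede--Kadison determinant $\Delta(Y)=\exp\Tr\log|Y|$. The Brown measure \cite{Brown} of $X$ is the probability measure $\mu_X$ such that
$$\log\Delta(X-z)=k\int\log|z-w|\,\mu_X(dw),\qquad z\in\C .$$
Tuples $Y^{(n)}$ of $n\times n$ matrices \emph{converge strongly} to $a=(a_1,\dots,a_d)$ if the normalized trace and the norm of every $*$-polynomial in $Y^{(n)}$ converge to those of the same polynomial in $a$.

Strong convergence confines the eigenvalues of $P(Y^{(n)})$ to a neighborhood of $\spec X$. This does not answer the question, because the inclusion $\supp\mu_X\subset\spec X$ can be strict \cite{HL}. Equality has been established for particular models, see \cite{HL,AK,HH,KPZ,Miy}, and the general non-normal problem is discussed in \cite[Section 6.9]{vH}. The one result we know of that covers arbitrary polynomials is a recent theorem of Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ}. They prove $\supp\mu_X=\spec X$ when $k=1$ and all the $a_i$ are semicircular, and obtain the convergence of the spectrum for polynomials in GUE matrices. Their proof uses the quadratic Dyson equation and the rotation invariance of semicircular families. Neither is available for Haar unitaries, or for matrices with prescribed spectrum as in the single ring theorem.

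We determine exactly which laws can be allowed. Call a compactly supported probability measure $\mu$ \emph{regular} if
\begin{equation}\label{reg}
\int\frac{\mu(dt)}{|t-x|^2}=\infty\qquad\text{for every }x\in\supp\mu .
\end{equation}
The condition holds at $x$ as soon as $\limsup_{r\to0}r^{-2}\mu(B(x,r))>0$, and in particular at atoms. Thus the uniform law on the circle, all finitely supported laws, and the semicircle and Marchenko--Pastur laws are regular. So is any density on finitely many intervals that is bounded below by a positive multiple of the distance to their endpoints.

\begin{theorem}\label{theo-main}
If $\mu_1,\dots,\mu_d$ are regular, then for every $k$ and every $P$,
$$\supp\mu_X=\spec X .$$
Conversely, if \eqref{reg} fails for $\mu_1$ at $x\in K_1$ and $a_2$ is a Haar unitary, then the equality fails for $X=a_2(a_1-x)$.
\end{theorem}

The counterexample is a single ring operator. In this sense, the single ring model detects every law for which the equality can fail. For random matrices we obtain the following.

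\begin{theorem}\label{theo-matrix}
Let $Y^{(n)}$ be $d$-tuples of $n\times n$ random matrices and $A_n=P(Y^{(n)})$.
\begin{enumerate}
\item If the $\mu_i$ are regular and $Y^{(n)}$ converges strongly to $a$ almost surely, then
$$\max_{\lambda\in\spec A_n}\dist(\lambda,\supp\mu_X)\to0\qquad\text{almost surely.}$$
\item If the $Y_i^{(n)}$ are independent and Haar distributed on $\mathcal U(n)$, and the $a_i$ are Haar unitaries, then $\spec A_n$ converges almost surely to $\supp\mu_X=\spec X$ in the Hausdorff distance. In particular, the spectral radius of $A_n$ converges to that of $X$.
\end{enumerate}
\end{theorem}

By the theorem of Collins and Male \cite{CM}, strong convergence holds almost surely if the $Y_i^{(n)}$ are independent and each is either Haar unitary or of the form $U_iD_iU_i^*$. Here $U_i$ is Haar unitary and $D_i$ is a deterministic Hermitian or unitary matrix whose empirical measure converges to $\mu_i$ and whose spectrum converges to $K_i$.

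The most striking feature of the single ring theorem, the connectedness of the support, also has a general form.

\begin{corollary}\label{cor}
If the $\mu_i$ are regular and the $K_i$ are connected, then $\supp\mu_X$ has at most $k$ connected components, and the mass of each is a multiple of $1/k$.
\end{corollary}

\begin{remark}
The first part of Theorem \ref{theo-matrix} is the analogue of what \cite{GZ} adds to \cite{GKZ}. The opposite inclusion, that each point of the support is a limit of eigenvalues, follows whenever the empirical measures converge to $\mu_X$. We prove it here only for Haar unitary matrices. For the particular polynomial $UT$, the assumptions of \cite{GZ} do not imply ours: they allow outliers in $T_n$, and they exclude the failure of \eqref{reg} only at $x=0$.
\end{remark}

\subsection{Background and description of the proof}

In \cite{GZ} the support is known from the formulas of \cite{HL}, and invertibility outside it follows from a spectral radius estimate. For a general polynomial there is no such formula. As in \cite{CKMYZ}, we must deduce the invertibility of $X-z$ from the sole fact that $\log\Delta(X-z)$ is harmonic. We do so by playing two properties of the approximate kernels of $X-z$ against each other.

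First, on a disc of harmonicity, the approximate kernels for \emph{all} $z$ are dominated by a single positive operator whose trace is comparable to the dimension of one of them (Lemma \ref{lem-dom}). This comes from an outer factorization and Harnack's inequality, and does not use freeness. Second, freeness forces the approximate kernels at different values of $z$ to be asymptotically orthogonal, with finitely many exceptions for each $z$ (Lemma \ref{lem-orth}). Both can hold only if there are no approximate kernels at all.

Regularity enters at one place: it keeps the poles of the subordinated resolvents away from the sets $K_i$ (Lemma \ref{lem-good}). This gives the compactness needed for the second property. It also shows that the dimensions of the approximate kernels follow a power law (Lemma \ref{lem-scale}), although no smoothness of the $\mu_i$ is assumed.

Several tools are borrowed. The expansion of the resolvent in alternating words and the subordination equations are classical, see \cite{Lehner,BMS}. Formula \eqref{IB} is of Ihara--Bass type, as in \cite{BC}, and \eqref{Bethe} has a counterpart for periodic operators on trees \cite{BBGSS}. Lemma \ref{lem-test} adapts an argument of Klep and Vol\v{c}i\v{c} \cite{KV}. The fixed point analysis in Lemma \ref{lem-orth} is familiar from the theory of finitely correlated states \cite{FNW}.

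\subsection*{Notation}
The letters $c,C$ stand for positive constants, not necessarily the same at each occurrence. For a matrix $Y$ over $\M$, $E[Y]$ is the scalar matrix obtained by applying $\tau$ to each entry. We put $\langle Y,Y'\rangle=\Tr(YY'^*)$ and $\|Y\|_2^2=\langle Y,Y\rangle$. From \cite{Brown} we use that $\Delta$ is multiplicative, that on a block triangular matrix it is the product over the diagonal blocks, and that $\log\Delta$ is subharmonic along holomorphic families. By freeness, $L^2(\M)$ is the orthogonal sum of $\C$ and of the spaces
$$L^2_0(\mu_{i_1})\otimes\dots\otimes L^2_0(\mu_{i_l}),\qquad i_1\ne i_2\ne\dots\ne i_l,$$
where $L^2_0$ denotes centered functions. Their elements are called \emph{words} of length $l$ starting with $i_1$.

\section{Preliminaries: pencils and subordination}

\subsection{Pencils}
A \emph{pencil} is an expression $\ell(x)=\ell_1(x_1)+\dots+\ell_d(x_d)$, where the $\ell_i$ are continuous functions on $K_i$ with values in square matrices of a common size. A \emph{point} of size $N$ is a tuple $y\in M_N(\C)^d$ in which each $y_i$ is diagonalizable, not necessarily normal, with spectrum in $K_i$. Points of size $1$ are called scalar. By functional calculus, a pencil can be evaluated at $a$ and at every point. When we evaluate $P$ at a point, we read $x_i^*$ as $x_i$ if $a_i$ is self-adjoint and as $x_i^{-1}$ if $a_i$ is unitary.

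Multiplication by unitriangular matrices turns
\begin{equation}\label{higman}
\begin{pmatrix}F+gh&0\\0&1\end{pmatrix}\text{ into }\begin{pmatrix}F&g\\-h&1\end{pmatrix},\qquad
\begin{pmatrix}F+bx^{-1}&0\\0&x\end{pmatrix}\text{ into }\begin{pmatrix}F&b\\-1&x\end{pmatrix}.
\end{equation}
Applying these moves repeatedly to $P-z$ gives an affine pencil $L_z(x)=b_0-ze+\sum_ib_ix_i$, of some size $m$. We write $L_z$ for $L_z(a)$. It is invertible exactly when $X-z$ is, and for every point $y$,
\begin{equation}\label{lin}
\Delta(L_z)=\Delta(X-z),\qquad |\det L_z(y)|=|\det(P(y)-z)| .
\end{equation}

Let $\bone$ be a column of $d$ identity blocks. Conjugating by a scalar matrix that maps $\bone$ to the first basis column shows that
\begin{equation}\label{syl}
\begin{gathered}
1+\bone\,(\lambda_1,\dots,\lambda_d)\ \text{ is similar to a block triangular matrix}\\
\text{with diagonal blocks }\ 1+\textstyle\sum_i\lambda_i,\ 1,\dots,1 .
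\end{gathered}
\end{equation}

We next describe a normal form. Let $\ell$ be a pencil, $t^0$ a scalar point and $I\subset\{1,\dots,d\}$. Assume that $\ell_j$ is affine for $j\notin I$, and that $\ell$ is invertible at $t^0$ and at all scalar points that differ from $t^0$ in a single coordinate $j\in I$. Write $\ell(t^0)^{-1}\ell(x)=1+\sum_j\lambda_j(x_j)$ with $\lambda_j(t_j^0)=0$. Put $D_j=1+\lambda_j$ for $j\in I$ and $D_j=1$ otherwise, and define
$$\ell'(x)=\big(1+\bone\,(\lambda_1,\dots,\lambda_d)\big)\diag(D_j)^{-1}=1+\sum_jB_j(x_j).$$
Only the $j$th block column of $B_j$ is nonzero. For $j\notin I$ all its entries equal $\lambda_j$. For $j\in I$ they equal $\lambda_j(1+\lambda_j)^{-1}$, except for the diagonal entry, which is $0$. By \eqref{syl}, $\ell$ and $\ell'$ are invertible at the same arguments, and their determinants differ only by those of $\ell(t^0)$ and of the $D_j$.

The \emph{letters} $\alpha$ are the indices $j\notin I$ and the pairs $(j,t)$ with $j\in I$, $t\in K_j\setminus\{t_j^0\}$. In the first case let $B_\alpha$ be the slope of the affine function $B_j(\cdot)$, and in the second let $B_\alpha=B_j(t)$. Write $\alpha\sim\alpha'$ if both letters are pairs with the same $j$. Then
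\begin{equation}\label{zero}
B_\alpha B_{\alpha'}=0\quad\text{whenever }\alpha\sim\alpha' .
\end{equation}
For $j\notin I$ and $\beta\in\C$, let $\chi_{j,\beta}$ be the scalar tuple equal to $\beta$ at the letter $j$ and to $0$ at all other letters.

\begin{lemma}\label{lem-test}
Let $f$ be a noncommutative polynomial in the letters, without constant term. There is a tuple of matrices $y$, in which $y_j$ is diagonalizable with spectrum in $K_j$ for $j\in I$, such that
$$\det\ell'(y)=\det(1-f(B)),\qquad \det\big(1+\beta(y_j-t_j^0)\big)=1-f(\chi_{j,\beta})\quad(j\notin I,\ \beta\in\C).$$
\end{lemma}

\begin{proof}
Discard the letters $(j,t)$ that do not occur in $f$. The first move in \eqref{higman}, applied to $1-f$, gives $w_\alpha\in M_N(\C)$ with $\det(1+\sum C_\alpha\otimes w_\alpha)=\det(1-f(C))$ for every matrix tuple $C$. Consider a direct sum of copies of $\C^N$, indexed by $0$ and by the letters $(j,t)$, with coordinate maps $\pi_0,\pi_\alpha$. Let $\pi_j=0$ for $j\notin I$, and put
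$$u_\alpha=\pi_0+\pi_\alpha,\qquad v_\alpha=\pi_0^*w_\alpha+\sum_{\alpha'\sim\alpha}\pi_{\alpha'}^*(\delta_{\alpha\alpha'}-w_\alpha),\qquad p_\alpha=v_\alpha u_\alpha .$$
Then $u_{\alpha'}v_\alpha$ equals $\delta_{\alpha\alpha'}$ if $\alpha'\sim\alpha$, and $w_\alpha$ otherwise. For each $j\in I$ the $p_{j,t}$ are therefore mutually annihilating idempotents. Set $y_j=t_j^0+\sum_t(t-t_j^0)p_{j,t}$ for $j\in I$ and $y_j=t_j^0+p_j$ for $j\notin I$, so that $\ell'(y)=1+\sum B_\alpha\otimes p_\alpha$.

By \eqref{zero}, $\tr(B_{\alpha_1}\cdots B_{\alpha_r})=0$ if two cyclically consecutive letters are related by $\sim$. For $r=1$ this holds because then $B_{\alpha_1}^2=0$. In all other cases $\tr(p_{\alpha_1}\cdots p_{\alpha_r})=\tr(w_{\alpha_1}\cdots w_{\alpha_r})$. Hence $\sum B_\alpha\otimes p_\alpha$ and $\sum B_\alpha\otimes w_\alpha$ have the same nonzero eigenvalues, which gives the first identity. The second follows from $\det(1+\beta v_ju_j)=\det(1+\beta w_j)$.
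\end{proof}

\subsection{Subordination}
Consider a pencil $\mathcal H(x)=\Lambda+\sum_ih_i(x_i)$ of size $s$, where $\Im\Lambda$ is positive definite and $h_i(t)=c_it+c_i^*\bar t$ with $c_i\in M_s(\C)$. Note that $\bar t$ equals $t$ or $1/t$ on $K_i$. Let $G=\mathcal H(a)^{-1}$.

\begin{lemma}\label{lem-sub}
There are unique matrices $\omega_1,\dots,\omega_d$ with $\Im\omega_i>0$, and $M$ invertible, such that
\begin{equation}\label{sub}
\int(\omega_i+h_i(t))^{-1}\mu_i(dt)=M\quad(1\le i\le d),\qquad\sum_i\omega_i=\Lambda+(d-1)M^{-1}.
\end{equation}
Define the centered functions $T_i=M^{-1}(\omega_i+h_i)^{-1}-1$, and let $\bT(x)$ be the pencil whose $(j,i)$ block is $T_i(x_i)$ for $j\ne i$ and $0$ for $j=i$. Then, in $L^2$,
\begin{equation}\label{words}
G=M+M\sum_{l\ge1}\ \sum_{i_1\ne\dots\ne i_l}T_{i_1}(a_{i_1})\cdots T_{i_l}(a_{i_l}).
\end{equation}
Let $q_i(t)$ be $\det(\omega_i+h_i(t))$, multiplied by $t^s$ if $a_i$ is unitary, and by a positive constant so that $\max_{K_i}|q_i|=1$. There is $\gamma\in\R$ such that, for all points $y$ of any size $N$,
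\begin{align}
|\det\mathcal H(y)|&=e^{N\gamma}\,|\det(1-\bT(y))|\,\prod_i|\det q_i(y_i)|,\label{IB}\\
\log\Delta(\mathcal H(a))&=\gamma+\sum_i\int\log|q_i|\,d\mu_i .\label{Bethe}
\end{align}
\end{lemma}

\begin{proof}
Let $\Theta_i(\omega)=(\int(\omega+h_i)^{-1}d\mu_i)^{-1}-\omega$. The Schur complement formula for $L^2(\mu_i)=\C\oplus L^2_0(\mu_i)$ shows that $\Im\Theta_i\ge0$, and that $\Theta_i$ is bounded on $\{\Im\omega>\epsilon\}$ for each $\epsilon>0$. The system \eqref{sub} is equivalent to $\omega_i=\Lambda+\sum_{j\ne i}\Theta_j(\omega_j)$. If $\Im\Lambda\ge2\epsilon$ and $R$ is large, the right side maps $\{\Im\omega_i>\epsilon,\ \|\omega_i\|<R\}$ strictly into itself, and this domain contains every solution. As in \cite{BMS}, the Earle--Hamilton theorem gives a unique solution, holomorphic in $\Lambda$.

Summing $(\omega_i+h_i)M=(1+T_i)^{-1}$ over $i$ gives
\begin{equation}\label{HM}
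\mathcal HM=1-\sum_iT_i(1+T_i)^{-1}.
\end{equation}
Also $(1-\bT)\diag(1+T_i)^{-1}=1-\bone\,(T_i(1+T_i)^{-1})_i$. Together with \eqref{syl}, these identities give \eqref{IB}. They also give \eqref{Bethe}, with the same $\gamma$, up to an additional term $\log\Delta(1-\bT(a))$.

When $\Lambda$ is close to a large multiple of $\ii$, the $T_i$ are small. Inverting \eqref{HM} by a Neumann series then yields \eqref{words}. Moreover $\log\Delta(1-\bT(a))=-\Re\sum_l\Tr(\bT(a)^l)/l=0$, because the entries of $\bT(a)^l$ are sums of words of length $l$. Finally, each word component of \eqref{words}, and both sides of \eqref{Bethe}, are real analytic in $\Lambda$. So these identities hold whenever $\Im\Lambda>0$.
\end{proof}

The $T_i$ may be unbounded as $\Im\Lambda\to0$, and we correct this by a change of basis. Let $F_j$ be the part of $M^{-1}G$ made of the constant term and the words not starting with $j$. Thus $F_j=1+\sum_{i\ne j}T_iF_i$. If $T,T'$ are centered matrix functions of $a_i$, and $F,F'$ contain no word starting with $i$, then
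\begin{equation}\label{tensor}
E[TF(T'F')^*]=\int T(t)\,E[FF'^*]\,T'(t)^*\mu_i(dt).
\end{equation}
Given an invertible $v\in M_s(\C)$, put
$$\Gamma_j=E[F_jvv^*F_j^*]\ge vv^*,\qquad\hat F_j=\Gamma_j^{-1/2}F_jv,\qquad S_{ji}=\Gamma_j^{-1/2}T_i\,\Gamma_i^{1/2}\quad(j\ne i).$$
Then
\begin{equation}\label{gauge}
\hat F_j=\Gamma_j^{-1/2}v+\sum_{i\ne j}S_{ji}\hat F_i,\qquad E[\hat F_j\hat F_j^*]=1,\qquad\sum_{i\ne j}\int S_{ji}S_{ji}^*\,d\mu_i\le1,
\end{equation}
the last by \eqref{tensor}. Let $\bS(x)=\sum_i\bS_i(x_i)$ be the pencil with blocks $S_{ji}(x_i)$ and zero diagonal blocks. It is similar to $\bT$, so it can replace $\bT$ in \eqref{IB}.

Let $\mathcal P_i$ be the finite dimensional space of restrictions to $K_i$ of polynomials of degree at most $2s$. Then $q_i$ and the entries of $q_i\bS_i$ belong to $\mathcal P_i$. By \eqref{gauge} they stay in a bounded subset of $\mathcal P_i$, whatever $\Lambda$ and $v$ are.

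\section{The support of the Brown measure -- proof of Theorem \ref{theo-main}}

In this section the $\mu_i$ are regular. We apply Lemma \ref{lem-sub} to $\mathcal H=H_z+\ii\eta$, $\eta>0$, where $H_z$ is the pencil given at scalar points by
$$H_z(t)=\begin{pmatrix}0&L_z(t)\\L_z(t)^*&0\end{pmatrix}.$$
If $y_i=g_iD_ig_i^{-1}$ with $D_i$ diagonal, and $y_i^\sharp=(g_i^*)^{-1}D_ig_i^*$, then $|\det H_z(y)|=|\det L_z(y)\det L_z(y^\sharp)|$. Hence, by \eqref{lin},
\begin{equation}\label{finite}
\text{for each point $y$, there are only finitely many $z$ with }\det H_z(y)=0 .
\end{equation}

Call $z$ \emph{degenerate} if there are $i$ and $x\in K_i$ such that $\det L_z(y)=0$ for all points $y$ with $x\in\spec y_i$.

\begin{lemma}\label{lem-deg}
Only countably many $z\notin\supp\mu_X$ are degenerate.
\end{lemma}

\begin{proof}
Let $I=\{j:K_j\text{ is finite}\}$ and fix a scalar point $t^0$. Let $\F\subset\C$ be a countable algebraically closed field containing the entries of $e,b_0,\dots,b_d$, the coordinates of $t^0$, and the sets $K_j$, $j\in I$. Suppose that $z_0\notin\F$ is degenerate, with $i$ and $x$ as in the definition. We show that $z_0\in\supp\mu_X$.

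For a scalar point $t\in\F^d$, $\det L_z(t)$ is a nonzero polynomial in $z$ over $\F$, so it does not vanish at $z_0$. Therefore $x\notin\F$, and in particular $i\notin I$ and $x\ne t_i^0$. For the same reason the normal form of $L_z$ is defined for $z$ near $z_0$. Its coefficients $B_\alpha(z)$ have entries in $\F(z)$.

Let $\beta_0=-1/(x-t_i^0)$. We claim that $\chi=\chi_{i,\beta_0}$ is a composition factor of the tuple $(B_\alpha(z_0))$, viewed as a representation of the free algebra on the letters. If not, the Chinese remainder theorem gives a polynomial $f$ with $f(\chi)=1$ that vanishes at the zero tuple and on all composition factors. Then $f(B(z_0))$ is nilpotent, and Lemma \ref{lem-test} gives $y$ with $\det L_{z_0}(y)\ne0$ and $x\in\spec y_i$. After a small perturbation that keeps the eigenvalue $x$, all the $y_j$ with $j\notin I$ are diagonalizable. The determinant is a nonzero polynomial in their other eigenvalues, so these can be moved into the infinite sets $K_j$ without making it vanish. This contradicts degeneracy and proves the claim.

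Let $\mathcal O$ be the ring of holomorphic germs at $z_0$ that are algebraic over $\F(z)$. Since $z_0$ is transcendental over $\F$, it contains $\F(z)$, and so it is a field. By the implicit function theorem, evaluation at $z_0$ maps $\mathcal O$ isomorphically onto the algebraic closure of $\F(z_0)$ in $\C$. A composition series over this algebraically closed field remains one over $\C$. Hence there is an invertible matrix $g$ over $\mathcal O$ such that the tuple $g(z)^{-1}B_\alpha(z)g(z)$ is block triangular, with one diagonal block equal to $\chi_{i,\beta(z)}$, where $\beta\in\mathcal O$ and $\beta(z_0)=\beta_0$.

Put $x(z)=t_i^0-1/\beta(z)$. This germ is not constant, because constants in $\mathcal O$ belong to $\F$ and $x(z_0)=x\notin\F$. Its derivative is thus a nonzero element of the field $\mathcal O$, and so $x'(z_0)\ne0$. By the triangular form, near $z_0$ the function $\log\Delta(L_z)$ is a sum of subharmonic functions, one of which is
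$$\log\Delta\big(1+\beta(z)(a_i-t_i^0)\big)=\log|\beta(z)|+\int\log|t-x(z)|\,\mu_i(dt).$$
Since $x(z_0)\in K_i$, the Laplacian of this term charges every neighborhood of $z_0$.
\end{proof}

Call $z$ \emph{good} if there is $c>0$ such that, whenever $|z'-z|<c$ and $0<\eta<c$, the functions $q_i$ attached to $H_{z'}+\ii\eta$ satisfy $|q_i|\ge c$ on $K_i$. The good values form an open set. The next lemma is our a priori estimate.

\begin{lemma}\label{lem-good}
All but countably many $z\notin\supp\mu_X$ are good.
\end{lemma}

\begin{proof}
Choose countable dense sets $K_i'\subset K_i$ containing all atoms of $\mu_i$. By Lemma \ref{lem-deg} and \eqref{finite}, we may assume that $z$ is not degenerate and that $\det H_z(t)\ne0$ for all $t\in\prod K_i'$.

Let $(z_n,\eta_n)\to(z,0)$, and let $q_{i,n},\gamma_n,\bS_n$ be attached to $\mathcal H_n=H_{z_n}+\ii\eta_n$, with $v=1$. After passing to a subsequence, $q_{i,n}\to q_i$ in $\mathcal P_i$, and $q_{i,n}\bS_{i,n}$ converges as well. It suffices to show that the sets $Z_i=\{t\in K_i:q_i(t)=0\}$ are empty.

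Each $Z_i$ is a finite proper subset of $K_i$, so $\theta=\max_i\mu_i(Z_i)<1$. The sequence $\bS_{i,n}(t)$ converges for $t\in K_i\setminus Z_i$. By \eqref{gauge}, it is also bounded if $t$ is an atom.

\medskip\noindent{\bf Step 1.} We first treat the atoms. If $Z_i$ contains atoms, let $t_i=t_{i,n}$ be one of them at which $|q_{i,n}|$ is smallest. Otherwise fix $t_i\in K_i'\setminus Z_i$. The scalar point $t$ takes finitely many values, so $\bS_n(t)$ is bounded and $|\det\mathcal H_n(t)|\ge c$ for large $n$. By \eqref{IB}, $-\sum_i\log|q_{i,n}(t_i)|\le\gamma_n+C$. All terms on the left are nonnegative, and therefore
\begin{equation}\label{atoms}
-\sum_i\int_{Z_i}\log|q_{i,n}|\,d\mu_i\le\theta(\gamma_n+C).
\end{equation}

\medskip\noindent{\bf Step 2.} Let $x\in Z_i$. Since $z$ is not degenerate, there is a point $y$, of some size $N_x$, with $x\in\spec y_i$ and $\det L_z(y)\ne0$. The unitary group is Zariski dense in the general linear group, so we can take the $y_j$ normal. Then $\det H_z(y)\ne0$.

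Mark one copy of the eigenvalue $x$ of $y_i$. An element of $K_j$ that is not an atom is not isolated in $K_j$. So, after a small perturbation, each unmarked eigenvalue of each $y_j$ is either an atom or lies outside $Z_j$. Now replace the marked eigenvalue by $t\in K_i$ and apply \eqref{IB}, using $|q_{j,n}|\le1$ at the unmarked eigenvalues. For $t$ in a neighborhood $V_x$ of $x$ in $K_i$, and for large $n$, we get
\begin{equation}\label{local}
-\log|q_{i,n}(t)|\le N_x\gamma_n+C\log\big(2+\|\bS_{i,n}(t)\|\big).
\end{equation}

\medskip\noindent{\bf Step 3.} Shrink the $V_x$ so that, for each $i$, they are disjoint, and so that
$$\epsilon=\sum_i\sum_{x\in Z_i}N_x\,\mu_i(V_x\setminus\{x\})<1-\theta .$$
In \eqref{Bethe}, use \eqref{atoms} on $Z_i$, use \eqref{local} and \eqref{gauge} on the sets $V_x\setminus\{x\}$, and use $|q_{i,n}|\ge c$ on the rest of $K_i$. Since $\log\Delta(\mathcal H_n(a))\le C$, this gives $\gamma_n\le C+(\theta+\epsilon)\gamma_n$. Thus $\gamma_n\le C$, and \eqref{local} becomes
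\begin{equation}\label{local2}
|q_{i,n}(t)|\ge c\,\big(2+\|\bS_{i,n}(t)\|\big)^{-C},\qquad t\in V_x .
\end{equation}

\medskip\noindent{\bf Step 4.} If $x\in Z_i$ is an atom, \eqref{local2} at $t=x$ contradicts $q_i(x)=0$. Otherwise $x$ is not isolated in $K_i$. The limit of $\bS_{i,n}$ on $K_i\setminus Z_i$ is a rational function, and it is square integrable there by Fatou's lemma. By \eqref{reg} it has no pole at $x$. Then \eqref{local2} bounds $|q_i|$ from below on a punctured neighborhood of $x$ in $K_i$, which again contradicts $q_i(x)=0$.
\end{proof}

We measure approximate kernels with the functions
$$\varphi_\eta(t)=\prod_{l=1}^Q\frac{l^2\eta^2}{t^2+l^2\eta^2},$$
where $Q$ is a positive integer. The lower right block of $(H_z(a)+\ii\eta)^{-1}$ is $-\ii\eta(|L_z|^2+\eta^2)^{-1}$. By partial fractions there are constants $c_l'$ such that
\begin{equation}\label{partial}
\varphi_\eta(|L_z|)=\eta\sum_{l=1}^Qc_l'\,\big[(H_z(a)+\ii l\eta)^{-1}\big]_{22}.
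\end{equation}

We also record that if a contour avoids $\spec X$ and bounds an open set $D$, then the Riesz idempotent $e_D$ of $X$ satisfies
\begin{equation}\label{riesz}
\Tr e_D=k\,\mu_X(D).
\end{equation}
Indeed, $\Tr(z-X)^{-1}=2\partial_z\log\Delta(X-z)=k\int(z-w)^{-1}\mu_X(dw)$ outside the spectrum. If $D$ meets the spectrum, then $e_D$ is similar to a nonzero projection, so $\mu_X(D)>0$.

\begin{lemma}\label{lem-scale}
Suppose that $z_0\in\spec X\setminus\supp\mu_X$. There are $0<r_1<r_3<\dist(z_0,\supp\mu_X)$, an integer $Q$ and $0<p<2Q$ such that all $z$ with $r_1\le|z-z_0|\le r_3$ are good, and
\begin{equation}\label{scale}
C^{-1}\eta^p\le\max_{|z-z_0|=r}\Tr\varphi_\eta(|L_z|)\le C\eta^p,\qquad r\in[r_1,r_3],\quad0<\eta\le1 .
\end{equation}
\end{lemma}

\begin{proof}
We use the structure $\R_{\rm an}$, whose definable sets are obtained by first order formulas from polynomials and from analytic functions restricted to compact boxes. A definable function of one variable has a convergent Puiseux expansion at $0^+$, see \cite{vdD}.

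By Lemma \ref{lem-good}, some circle around $z_0$ of radius less than $\dist(z_0,\supp\mu_X)$ consists of good values. So does a thin closed annulus $\mathcal A$ around it. By compactness, $|q_i|\ge c$ on $K_i$ for $z\in\mathcal A$ and $\eta\le\eta_0$.

If $K_i$ is infinite, the polynomials $q_i$ thus range in a compact set of polynomials without zeros on $K_i$. Cover it by finitely many closed boxes of such polynomials. The functions $q\mapsto\int t^jq(t)^{-1}\mu_i(dt)$ are analytic near these boxes, and they express the integral in \eqref{sub}. If $K_i$ is finite, that integral is rational in $\omega_i$. Hence \eqref{sub}, with the side condition that for infinite $K_i$ a multiple of $q_i$ lies in one of the boxes, is a first order condition. By uniqueness, $M=E[(H_z(a)+\ii\eta)^{-1}]$ is definable on $\mathcal A\times(0,\eta_0]$. By \eqref{partial}, the maximum in \eqref{scale}, which we call $f_Q(r,\eta)$, is definable for $\eta\le\eta_0/Q$.

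Fix a radius $r$ of $\mathcal A$. By \eqref{riesz}, the circle $|z-z_0|=r$ contains some $z\in\spec X$. We claim that $\Tr|L_z|^{-2Q}=\infty$ for some $Q$. Otherwise the definable function $\Tr(|L_z|^2+\eta^2)^{-1}$ has the asymptotic expansion $\sum_{j\ge0}(-\eta^2)^j\Tr|L_z|^{-2j-2}$. This must be its Puiseux series, so it converges. The moments of $|L_z|^{-1}$ then grow at most exponentially, and $L_z$ is invertible, a contradiction. (Compare \cite[Theorem 2.6]{HH}.)

For this $Q$, $\eta^{-2Q}f_Q(r,\eta)\to\infty$ as $\eta\to0$. On the other hand, $L_z$ has no kernel for $z\in\mathcal A$, since $\Delta(L_z)>0$. So $f_Q(r,\eta)\to0$ by Dini's theorem. The Puiseux expansion now gives the two bounds in \eqref{scale} for this $r$, with a rational $p\in(0,2Q)$ and an integer $C$. For each triple $(Q,p,C)$, the set of $r$ for which the bounds hold is closed. By Baire's theorem one of these countably many sets contains an interval.
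\end{proof}

We turn to the orthogonality of the approximate kernels. From now until the end of the proof of Theorem \ref{theo-main}, $\eta_n=1/n$ and limits are taken along a fixed free ultrafilter.

\begin{lemma}\label{lem-orth}
Fix $Q$. For $r$ in some index set, let $z_n^r\to z^r$, where the $z^r$ are good and pairwise distinct. Assume that for each $r$ the unit vectors
$$\xi_n^r=\varphi_{\eta_n}(|L_{z_n^r}|)\big/\|\varphi_{\eta_n}(|L_{z_n^r}|)\|_2$$
converge weakly to $0$ in $L^2$. Then for each $r$ there are only finitely many $r'$ with $\lim\langle\xi_n^r,\xi_n^{r'}\rangle\ne0$.
\end{lemma}

\begin{proof}
We attach a limiting pencil $\bS$ to each index. We then show that two correlated indices share a factor of their pencils, and that this factor determines $z^r$ up to finitely many choices.

\medskip\noindent{\bf Step 1.} Fix $r$ and drop it from the notation. Apply Lemma \ref{lem-sub} to $\mathcal H_n=\bigoplus_{l=1}^Q(H_{z_n}+\ii l\eta_n)$. By uniqueness the $\omega_i$ are direct sums. Since $z$ is good, $|q_{i,n}|\ge c$ on $K_i$, and then $\gamma_n\le C$ by \eqref{Bethe}.

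By \eqref{partial}, after padding with zeros, $\xi_n=u_nG_nv_n$ with square scalar matrices $u_n,v_n$. Changing $\xi_n$ by $o(1)$ in $L^2$, we may assume that $v_n$ is invertible, and we use it as $v$ in \eqref{gauge}. Omitting $n$ on the right,
$$\xi_n=uMv+\sum_i\rho_i\hat F_i,\qquad\rho_i=uMT_i\Gamma_i^{1/2},\qquad\|\xi_n\|_2^2=\|uMv\|_2^2+\sum_i\|\rho_i\|_2^2 .$$
The entries of $q_i\rho_i$ and $q_iS_{ji}$ are bounded in $\mathcal P_i$, and $|q_i|\ge c$. Hence $\rho_i$ and $S_{ji}$ converge uniformly on $K_i$. From now on these symbols, and $\bS$, denote the limits. By \eqref{IB}, for every point $y$,
\begin{equation}\label{locus}
\det(1-\bS(y))=0\quad\Longrightarrow\quad\det H_z(y)=0 .
\end{equation}
The constant terms $uMv$ and $\Gamma_j^{-1/2}v$ are bounded, so they converge too. By the recursion in \eqref{gauge}, for each $l$ the component of $\xi_n$ on words of length at most $l$ converges in norm. Its limit is $0$, because $\xi_n\to0$ weakly.

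\medskip\noindent{\bf Step 2.} Let primes refer to a second index, and suppose that $\lim\langle\xi_n,\xi_n'\rangle\ne0$. On $d$-tuples of matrices define
$$\Phi(O)_j=\sum_{i\ne j}\int S_{ji}\,O_i\,S_{ji}'^*\,d\mu_i=V_j^*\,\mathbf O\,V_j' .$$
Here $V_j:\C^s\to\bigoplus_{i\ne j}L^2(\mu_i;\C^s)$ maps $w$ to $(S_{ji}^*w)_{i}$, and $\mathbf O$ acts as $O_i$ on the $i$th summand. By \eqref{gauge}, $V_j$ and $V_j'$ are contractions. So $\Phi$ is a contraction for the norm $\max_j\|O_j\|$.

Let $O_j^0=\lim E[\hat F_j\hat F_j'^*]$. Words of length at most $l$ do not contribute to the limit of $\langle\xi_n,\xi_n'\rangle$. Computing the contribution of the longer words by \eqref{tensor} and \eqref{gauge}, we obtain
$$\lim\langle\xi_n,\xi_n'\rangle=\sum_i\tr\int\rho_i\,\Phi^l(O^0)_i\,\rho_i'^*\,d\mu_i\qquad\text{for every }l .$$
Averaging over $l$ shows that $\Phi$ has a nonzero fixed point $O$. Normalize it so that $\max_j\|O_j\|=1$.

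Let $W_j'=\ker(1-O_j^*O_j)$ and $W_j=O_jW_j'$. These spaces are not all zero. For $w\in W_j'$,
$$\|w\|=\|V_j^*\mathbf OV_j'w\|\le\|\mathbf OV_j'w\|\le\|V_j'w\|\le\|w\| ,$$
so equality holds throughout. The first equality gives $V_jO_jw=V_jV_j^*\mathbf OV_j'w=\mathbf OV_j'w$, and in particular $V_j$ is isometric on $W_j$. With the second equality and continuity in $t$, we get
$$S_{ji}'(t)^*w\in W_i',\qquad S_{ji}(t)^*O_jw=O_iS_{ji}'(t)^*w,\qquad t\in K_i .$$
Thus $W=\bigoplus W_j$ is invariant under all the $\bS_i(t)^*$, $W'=\bigoplus W_j'$ is invariant under all the $\bS_i'(t)^*$, and the two restrictions are unitarily equivalent.

Let $\bS^\circ$ be the compression of $\bS$ to $W$. It is a diagonal block in a block triangular form of both $\bS$ and $\bS'$. Its blocks $S^\circ_{ji}$ are centered, and $\sum_{i\ne j}\int S_{ji}^\circ S_{ji}^{\circ*}d\mu_i$ is the identity of $W_j$. Hence the entries of $\bS^\circ(a)^l$ are sums of words of length $l$, and by \eqref{tensor},
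\begin{equation}\label{critical}
\|\bS^\circ(a)^l\|_2^2=\dim W>0\qquad\text{for all }l .
\end{equation}

\medskip\noindent{\bf Step 3.} We claim that $\det(1-\bS^\circ(y))=0$ for some point $y$. Suppose not. Then $\ell=1-\bS^\circ$ has a normal form with $I=\{1,\dots,d\}$, and Lemma \ref{lem-test} gives $\det(1-f(B))\ne0$ for every $f$ without constant term. Applying this to the multiples of $f$, we see that every $f(B)$ is nilpotent. A matrix algebra consisting of nilpotent elements is nilpotent, so $\ell'(a)-1$ is nilpotent.

Consequently $1-\bS^\circ(a)$ has an inverse $Y$ whose entries are finite sums of products of at most $l_0$ continuous functions of single variables, for some $l_0$. Now
$$\sum_{l=0}^{2l_0+1}\bS^\circ(a)^l=Y-Y\,\bS^\circ(a)^{2l_0+2}.$$
The right side has no component of length $l_0+1$. Hence $\bS^\circ(a)^{l_0+1}=0$, contradicting \eqref{critical}.

\medskip\noindent{\bf Step 4.} By the Jordan--H\"older theorem, the family of matrices $(\bS_i(t))_{i,t}$ has finitely many composition factors $\sigma$, up to similarity. For each of them such that $\det(1-\sigma(y))$ vanishes at some point, choose one such point $y_\sigma$. This finite list depends only on $r$. If $r'$ is correlated with $r$, Steps 2 and 3 show that one of these $\sigma$ is also a composition factor of $\bS'$. Then $\det H_{z'}(y_\sigma)=0$ by \eqref{locus}. By \eqref{finite}, this leaves finitely many possibilities for $z'$, and hence for $r'$.
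\end{proof}

The last lemma extracts the opposite information from harmonicity.

\begin{lemma}\label{lem-dom}
Let $0<r_2<r_3<\dist(z_0,\supp\mu_X)$ and $\delta>0$. There is $R\in M_m(\M)$ with $0\le R\le1$ and
$$\Tr R\le\sup_{|z-z_0|=r_3}\Tr\log^+\big(\delta\,|L_z|^{-1}\big),$$
such that for all $|z-z_0|\le r_2$ the spectral projection $\Pi=1_{[0,\delta/2]}(|L_z|)$ satisfies
$$\Tr\Pi\le2\,\frac{r_3+r_2}{r_3-r_2}\,\Tr(R\,\Pi).$$
\end{lemma}

\begin{proof}
We use Arveson's factorization theorem \cite[Theorem 4.2.1]{Arv}: a bounded positive function on a circle, with values in a finite von Neumann algebra and with bounded inverse, is the boundary value of $A^*A$, where $A$ and $A^{-1}$ are bounded holomorphic functions on the disc with values in that algebra. Choose $A$ so that
$$A(z)^*A(z)=\max(|L_z^*|,\delta)^{-2}\qquad\text{on }|z-z_0|=r_3,$$
and put $g(z)=A(z)L_z$. The bounds $\|A\|\le1/\delta$ and $\|g\|\le1$ hold on the circle, hence in the disc. Multiplying $A$ on the left by a constant unitary, we may assume that $g(z_0)\ge0$. Set $R=1-g(z_0)$.

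The function $\log\Delta(A(z))$ is bounded and harmonic in the disc, and $\log\Delta(L_z)$ is harmonic near the closed disc. Since $|L_z|$ and $|L_z^*|$ have the same distribution, the mean value property shows that $-\log\Delta(g(z_0))$ is the average over the circle of
$$\Tr\log\max(|L_z|,\delta)-\Tr\log|L_z|=\Tr\log^+\big(\delta\,|L_z|^{-1}\big).$$
The inequality $1-t\le-\log t$ gives the bound on $\Tr R$.

Fix $z$ and $\Pi$ as in the statement. The function $w\mapsto\Re\Tr((1-g(w))\Pi)$ is harmonic and nonnegative in the disc, and equals $\Tr(R\Pi)$ at $z_0$. At $w=z$ it is at least $\frac12\Tr\Pi$, because $\|g(z)\Pi\|\le\|L_z\Pi\|/\delta\le1/2$. Harnack's inequality completes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{theo-main}.}
Suppose that $z_0\in\spec X\setminus\supp\mu_X$. Take $r_1,r_3,Q,p$ from Lemma \ref{lem-scale} and fix $r_2\in(r_1,r_3)$. Let $\nu^z$ be the spectral measure of $|L_z|$ with respect to $\Tr$. Since $\varphi_t\ge\varphi_1(1)$ on $[0,t]$, the upper bound in \eqref{scale} gives
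\begin{equation}\label{tail}
\nu^z([0,t])\le Ct^p,\qquad t>0,\quad r_1\le|z-z_0|\le r_3 .
\end{equation}
Write $\eta=\eta_n$. For $r\in[r_1,r_2]$, let $z_n^r$ attain the maximum in \eqref{scale}. The limits $z^r$ are good and pairwise distinct.

We have $\varphi_\eta(t)\le C(\eta/t)^{2Q}$ and $p<2Q$. By \eqref{tail}, the range $t>\kappa\eta$ therefore contributes at most $C\kappa^{p-2Q}\eta^p$ to $\int\varphi_\eta\,d\nu^z$. Fix $\kappa$ so large that this is less than half the lower bound in \eqref{scale}, and put
$$\Pi^r=1_{[0,\kappa\eta]}(|L_{z_n^r}|),\qquad\Psi^r=\varphi_\eta(|L_{z_n^r}|).$$
Uniformly in $r$ and $n$,
\begin{equation}\label{sizes}
c\eta^p\le\Tr\Pi^r\le C\eta^p,\qquad\Pi^r\le C\Psi^r,\qquad c\eta^p\le\|\Psi^r\|_2^2\le\Tr\Psi^r\le C\eta^p .
\end{equation}
Since $t^2\varphi_\eta(t)\le\eta^2$, the vectors $\xi_n^r=\Psi^r/\|\Psi^r\|_2$ satisfy $\|L_{z_n^r}\xi_n^r\|_2\le C\eta$. Their weak limit is thus annihilated by $L_{z^r}$, which has no kernel. So $\xi_n^r\to0$ weakly.

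Let $J$ be any integer. Lemma \ref{lem-orth} allows us to choose successively $J$ radii in $[r_1,r_2]$ whose vectors are pairwise asymptotically orthogonal. By \eqref{sizes}, $\Tr(\Pi^r\Pi^{r'})\le C\Tr(\Psi^r\Psi^{r'})=o(\eta^p)$ for any two of them. Apply Lemma \ref{lem-dom} with $\delta=2\kappa\eta$. By \eqref{tail},
$$\|R\|_2^2\le\Tr R\le\sup_{|z-z_0|=r_3}\int_0^\delta\nu^z([0,t])\,\frac{dt}t\le C\eta^p .$$
Summing over the chosen radii and using the Cauchy--Schwarz inequality,
$$cJ\eta^p\le\sum_r\Tr\Pi^r\le C\,\|R\|_2\,\Big\|\sum_r\Pi^r\Big\|_2\le C\eta^p\sqrt{J+o(1)} .$$
The constants do not depend on $J$, so this is impossible for large $J$. Hence $\spec X=\supp\mu_X$.

For the converse, $X=a_2(a_1-x)$ is $R$-diagonal and not invertible, while $|X|=|a_1-x|$ has an inverse in $L^2$. By \cite[Theorem 4.4]{HL}, $\supp\mu_X$ is an annulus with inner radius $\|\,|X|^{-1}\|_2^{-1}>0$. Thus $0\in\spec X\setminus\supp\mu_X$. \qed

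\medskip\noindent{\bf Proof of Corollary \ref{cor}.}
A law with connected support has a continuous quantile function, so it is the image of the uniform law on the circle under a continuous map. We may therefore take $a_i=f_i(u_i)$, with $f_i$ continuous and $u_i$ the generators of the reduced $C^*$-algebra of the free group. Idempotent matrices over this algebra have integer trace \cite{PV}. By \eqref{riesz}, every nonempty relatively open and closed subset of $\spec X$ has mass in $\{1/k,2/k,\dots,1\}$. Theorem \ref{theo-main} gives the claim. \qed

\section{Convergence of the support -- proof of Theorem \ref{theo-matrix}}

Let $s_{\min}$ denote the least singular value. For the second part of the theorem we need the following input to Girko's method. The proof treats near-singular inputs as a tube around an algebraic hypersurface, an idea from numerical analysis \cite{Demmel}. Polynomial anti-concentration is used for a similar purpose, for Wigner and i.i.d.\ matrices, by Han \cite{Han}.

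\begin{lemma}\label{lem-haar}
Let $U=(U_1,\dots,U_d)$ be independent Haar unitary matrices of size $n$, and let the $a_i$ be Haar unitaries. If $\Delta(L_z)>0$ and $z\notin\spec P(1,\dots,1)$, then $\frac1n\log|\det L_z(U)|\to\log\Delta(L_z)$ almost surely.
\end{lemma}

\begin{proof}
{\bf Step 1.} There is $\alpha>0$, independent of $n$, with the following property. If $s_{\min}(L_z(U))\le t$ and $t$ is small, then $\det L_z(U')=0$ for some $U'\in M_n(\C)^d$ with $\|U_i'-U_i\|\le Ct^\alpha$.

Indeed, let $\psi\in\C^m\otimes\C^n$ be a unit vector with $\|L_z(U)\psi\|\le t$. Choose subspaces $W_1\subset W_2\subset\C^n$, of dimensions $m$ and $(d+1)m$, with $\psi\in\C^m\otimes W_1$ and $U_iW_1\subset W_2$. The restrictions $y_i:W_1\to W_2$ of the $U_i$ are contractions. In adapted orthonormal bases, $(y,\psi)$ lies in a compact semialgebraic set that does not depend on $n$, and $\|L_z(U)\psi\|^2$ is a fixed real polynomial in $(y,\psi)$. If this polynomial has no zero on the set, the claim is vacuous. Otherwise {\L}ojasiewicz's inequality gives a zero $(y',\psi')$ in the set at distance at most $Ct^\alpha$. Let $U_i'$ equal $y_i'$ on $W_1$ and $U_i$ on $W_1^\perp$. Then $L_z(U')\psi'=0$.

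\medskip\noindent{\bf Step 2.} Let $F$ be a nonzero polynomial of degree at most $D$ on $\C^N$, and let $H$ be a standard Gaussian vector in $\R^N$. We claim that
\begin{equation}\label{tube}
\PP\big(F\text{ has a complex zero within distance }\epsilon\text{ of }H\big)\le CD^3\sqrt N\,\epsilon .
\end{equation}
Expand $F(H+w)/F(H)=1+\sum_{l\ge1}F_l(w)$ in homogeneous parts. On the event in \eqref{tube}, $|F_l(w)|\ge2^{-l}$ for some $l$ and some $|w|\le\epsilon$. Let $\zeta$ be an independent copy of $H$, and write $F_l=\sum f_\beta w^\beta$. Projection on the $l$th Wiener chaos and the Cauchy--Schwarz inequality give
$$\mathbb E_\zeta|F_l(\zeta)|^2\ge\sum_\beta|f_\beta|^2\beta!\ge(2\epsilon)^{-2l}.$$
The Carbery--Wright inequality \cite{CW} states that $\PP(|f(\zeta)|\le\theta^l\|f\|_{L^2})\le Cl\theta$ for nonzero real polynomials $f$ of degree at most $l$. Applied to the real or imaginary part of $F_l$, it shows that $|F_l(\zeta)|\ge(c/D\epsilon)^l$ with conditional probability at least $1/2$. In that case, by Vieta's formulas, $\lambda\mapsto F(H+\lambda\zeta)$ has a root of modulus at most $\epsilon'=CD^2\epsilon$. On the other hand, given $\zeta$ and the component of $H$ orthogonal to $\zeta$, the probability of such a root is at most $D\epsilon'|\zeta|$. This proves \eqref{tube}.

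\medskip\noindent{\bf Step 3.} Realize $U_i=V_i(1+\ii H_i)(1-\ii H_i)^{-1}$, with independent Haar unitary $V_i$ and standard Gaussian Hermitian $H_i$. Given $V$, the function $F(H)=\det L_z(U)\prod_i\det(1-\ii H_i)^{mn}$ is a polynomial of degree $O(n^2)$ in $dn^2$ variables. It is nonzero, since $\det L_z(1,\dots,1)\ne0$ and the Cayley transform is open.

Except with exponentially small probability, $\|H_i\|\le n$ for all $i$. A complex perturbation of $U$ of size $\epsilon\le n^{-2}$ then corresponds to a perturbation of $H$ of Euclidean size $O(n^3\epsilon)$. Steps 1 and 2 and the Borel--Cantelli lemma give a constant $C_1$ such that, almost surely, $s_{\min}(L_z(U))\ge n^{-C_1}$ for large $n$.

\medskip\noindent{\bf Step 4.} Put $\eta=n^{-1/20}$, $f_1(t)=\frac12\log(t+\eta^2)$ and $f_2(t)=\eta^2/(t+\eta^2)$. Parraud's estimate \cite[Theorem 1.1]{Parraud} gives, for smooth $f$,
$$\Big|\mathbb E\,\tfrac1n\tr f(|L_z(U)|^2)-\Tr f(|L_z|^2)\Big|\le Cn^{-2}(\log n)^2\|f\|_{C^7}.$$
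The restrictions of $f_1,f_2$ to a bounded interval $[0,C]$ have extensions with $C^7$ norm $O(\eta^{-14})$. The corresponding normalized traces are Lipschitz in $U$ with constant $O(n^{-1/2}\eta^{-2})$. On $\mathcal U(n)^d$, a $1$-Lipschitz function deviates from its mean by more than $t$ with probability at most $2e^{-cnt^2}$ \cite{MM}. So, almost surely, both traces are within $2n^{-1/2}$ of their free counterparts for large $n$.

By Step 3 and the inequality $\log(1+x)\le(1+\log(1+x))\,x/(1+x)$,
\begin{align*}
0\le\tfrac1n\tr f_1(|L_z(U)|^2)-\tfrac1n\log|\det L_z(U)|&\le C\log n\cdot\tfrac1n\tr f_2(|L_z(U)|^2)\\
&\le C\log n\,\big(\nu^z([0,\sqrt\eta])+m\eta+2n^{-1/2}\big).
\end{align*}
This tends to $0$, because the logarithm is $\nu^z$-integrable. Finally, $\Tr f_1(|L_z|^2)\to\log\Delta(L_z)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{theo-matrix}.}
Strong convergence extends to polynomials with matrix coefficients, since injective $*$-homomorphisms of $C^*$-algebras are completely isometric. For large $C$ we have $s_{\min}(A_n-z)^2=C-\|C-|A_n-z|^2\|$. Hence, almost surely, $s_{\min}(A_n-z)\to s_{\min}(X-z)$ for all $z$. The convergence is locally uniform, as these functions are $1$-Lipschitz in $z$. By Theorem \ref{theo-main} the limit is positive outside $\supp\mu_X$. Since $\|A_n\|$ is bounded, the first part follows.

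In the Haar case the first part applies, by \cite{CM}. By Lemma \ref{lem-haar}, \eqref{lin} and Fubini's theorem, almost surely the logarithmic potentials of the empirical eigenvalue measures of $A_n$ converge to that of $\mu_X$ for almost every $z$. These measures live on a fixed compact set, and along any weakly convergent subsequence their potentials converge in $L^1_{\rm loc}$ to that of the limit. So they converge weakly to $\mu_X$. Every open disc that meets $\supp\mu_X$ therefore contains an eigenvalue of $A_n$ for large $n$. Covering the support by finitely many small discs proves the second part. \qed

\end{document}
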